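# Rainbow matchings of size δ in graphs with 2δ + 3 vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang asked how many vertices force a rainbow matching of size $\delta$ in a properly edge-coloured graph of minimum degree $\delta$. We prove that $2\delta+3$ vertices suffice for all large $\delta$. This is best possible for infinitely many $\delta$; the previous bound was $7\delta/2+2$. We also prove that $2\delta-1$ vertices force a rainbow matching of size $\delta-1$ for large $\delta$. This extends Montgomery's theorem on the Ryser–Brualdi–Stein conjecture from complete bipartite graphs to all graphs, and gives a short new proof of that theorem.

## 1. Introduction

All graphs are simple and, unless stated otherwise, properly edge-coloured. A matching is *rainbow* if its edges have distinct colours. Let $f(k)$ be the least integer such that every graph with minimum degree at least $k$ and at least $f(k)$ vertices has a rainbow matching of size $k$. Clearly $f(k)\ge 2k$ for $k\ge2$.

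Wang [12] asked whether $f(k)$ exists. Diemunsch, Ferrara, Moffatt, Pfender and Wenger showed that $6.5k$ vertices suffice, and with Lo they improved this to $98k/23$ [3]. Gyárfás and Sárközy [4] obtained $4k-3$, and Lo and Tan [6] obtained $4k-4$ for $k\ge4$. The best bound we know of is $7k/2+2$, due to Lo [5].

For graphs with minimum degree $\delta$ and at least $2\delta$ vertices, Gyárfás and Sárközy [4] found a rainbow matching of size at least $\delta-2\delta^{2/3}$. The special case $K_{\delta,\delta}$ is the setting of the Ryser–Brualdi–Stein conjecture on transversals of Latin squares. There Montgomery [9] proved the optimal bound $\delta-1$ for large $\delta$. His result and its variants in [2] require a complete or pseudorandom bipartite graph.

**Theorem 1.** *There is $k_0$ such that, for $k\ge k_0$, a properly edge-coloured graph $G$ on $n$ vertices has a rainbow matching of size $k$ if either*

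* *(a) $\delta(G)\ge k$ and $n\ge 2k+3$, or*
* *(b) $\delta(G)\ge k+1$ and $n\ge 2k+1$.*

Thus $f(k)\le 2k+3$ for large $k$. Part (b) replaces the error term $2\delta^{2/3}$ of [4] by $1$, and it contains Montgomery's theorem as the case $G=K_{k+1,k+1}$.

**Both bounds on $n$ are sharp for infinitely many $k$.** For (a), let $k=2^r-1$ with $r\ge2$. Take two disjoint copies of the complete graph on $\mathbb F_2^r$, with the Maamoun–Meyniel colouring $uv\mapsto u+v$. A rainbow matching of size $k$ would use every colour and miss two distinct vertices $u,v$ of the same copy. Summing its colours gives $u+v=0$, which is impossible. Hence $f(2^r-1)=2(2^r-1)+3$ for large $r$.

For (b), let $k$ be even and colour $K_{k,k}$ by the addition table of $\mathbb Z_k$, which has no transversal. Add a perfect matching inside each part, using a single new colour. The resulting graph has $2k$ vertices and minimum degree $k+1$, but no perfect rainbow matching.

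**Method.** Linear programming duality and an exchange argument reduce Theorem 1 to graphs in which every colour is an almost perfect matching. These need not be bipartite, connected or pseudorandom.

For such graphs we follow the plan of Montgomery [9]. We build an absorber for a family of interchangeable vertex pairs, and we incorporate leftover colours by moving a few uncovered vertices. Our implementation needs no algebraic analysis of the colouring. The interchangeable pairs come from an expander decomposition of the set of all vertex pairs, and we use three families of pairs chosen by averaging. No result of [9] is used.

## 2. Conventions and tools

The *elements* of a graph are its vertices and colours. We identify an edge with the set of its three elements. Two edges then share at most one element, and a rainbow matching is a set of pairwise disjoint edges. A set of elements is *tiled* if it is a union of disjoint edges. Deleting an element deletes all edges containing it.

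Our lemmas concern sequences of graphs whose order tends to infinity, and their conclusions hold for all sufficiently large members. Asymptotic estimates are uniform over the elements concerned. We often use the fact that if $O(N)$ nonnegative numbers have sum $o(N^2)$, then all but $o(N)$ of them are $o(N)$.

Besides the inequalities of Chernoff, Hoeffding and McDiarmid, we use four results.

* **(T1)** [4] A graph with minimum degree at least $i$ and at least $4i-3$ vertices has a rainbow matching of size $i$.
* **(T2)** [7] A linear 3-uniform hypergraph of maximum degree at most $\Delta$ has chromatic index at most $\Delta+O(\Delta^{2/3}\log^4\Delta)$.
* **(T3)** [8] For large $s$ there is a bipartite graph of maximum degree at most 100 with classes $I$ and $J\cup J'$, where $|I|=3s$ and $|J|=|J'|=2s$, such that $I$ has a perfect matching to $J\cup J''$ for every $s$-subset $J''\subseteq J'$.
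* **(T4)** [11] Let $P$ be a symmetric stochastic matrix on a finite set $K$, with diagonal entries at least $1/2$. If $\sum_{f\in S,\,g\notin S}P(f,g)\ge\Phi|S|$ whenever $|S|\le|K|/2$, then $|P^t(f,g)-1/|K||\le(1-\Phi^2/2)^t$ for all $f,g,t$.

Given nonnegative edge weights $x$, the *load* of an element is the total weight of the edges containing it. We call $x$ a *fractional matching* if all loads are at most 1. Its total weight is $|x|$.

**Lemma 2.** *If an $N$-vertex graph has a fractional matching $x$ with all weights at most $2N^{-1/2}$, then it has a rainbow matching of size at least $|x|-N^{0.9}$.*

*Proof.* Let $D=\sqrt N/2$, and keep each edge $e$ independently with probability $Dx(e)$. With high probability at least $D|x|-N$ edges are kept, and every element lies in at most $D+D^{2/3}$ of them. Partition the kept edges into rainbow matchings by (T2) and take the largest. ∎

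An $N$-vertex graph is *$\gamma$-dense* if every set of at least $(1/2-\gamma)N$ vertices spans at least $\gamma N^2$ edges. Here $0<\gamma\le1/10$ is always a constant. After deleting $o(N)$ vertices and $o(N^2)$ edges, such a graph is still $\gamma/2$-dense.

An $N$-vertex graph $H$ is *$k$-admissible* if $\delta(H)\ge N/2-o(N)$ and either

* (i) $H$ is $\gamma$-dense and $N\ge2k+1$, or
* (ii) $H$ is bipartite and both parts have at least $k$ vertices.

It is *near-Latin* if it has $N/2+o(N)$ colours and every element lies in $N/2+o(N)$ edges. This property survives the deletion of $o(N)$ elements.

## 3. Graphs with spare colours

The next proof uses the expansion of a random set of colour classes, an idea of Alon, Pokrovskiy and Sudakov [1].

**Lemma 3.** *Let $H$ be $k$-admissible. There is a constant $\eta>0$ such that the following holds whenever $N^{-0.07}\le p\le1/2$. If $H$ has a fractional matching $x$ with weights at most $N^{-1/2}$, colour loads at most $1-p$, and $|x|\ge k-\eta pN$, then $H$ has a rainbow matching of size $k$.*

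*Proof.* Put $\beta=\gamma/100$, taking $\gamma=1/10$ in case (ii), and put $\eta=\beta/40$. Reserve each colour independently with probability $p$. Let $R$ be the graph of edges with reserved colours, and write $A_R,A_H$ for the adjacency matrices. With high probability:

* $\delta(R)\ge(1/2-o(1))pN$.
* $\|A_R-pA_H\|\le N^{0.8}$. Indeed, only closed 4-walks in which every colour repeats contribute to $\mathbb E\operatorname{tr}(A_R-pA_H)^4$, and there are at most $3N^3$ of these.
* The weights $x/(1-p)$ on $H-R$ give every vertex a load within $N^{-0.2}$ of its load under $x$, by Hoeffding's inequality.

After rescaling, Lemma 2 gives a rainbow matching $M$ in $H-R$ with at least $k-2\eta pN$ edges. We augment $M$ repeatedly, each time using at most five new reserved colours.

Suppose that the process is stuck with $|M|<k$. Let $R'$ consist of the edges whose colours are reserved and have not yet been used. Then $\delta(R')\ge pN/3$. Let $e(S,T)$ count adjacent ordered pairs in $S\times T$. If $|S|\ge pN/3$ and $e_H(S,T)\ge\beta N|S|$, then
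$$e_{R'}(S,T)\ge p\beta N|S|-N^{0.8}\sqrt{|S|N}-10\eta pN|S|>N^{1.8}.\tag{1}$$

Write $u^*$ for the partner of $u$ in $M$, and let $v$ be uncovered. All $R'$-neighbours of $v$ are covered; let $S_v$ be the set of their partners. Let $T_v$ be the set of vertices $t$ for which there are at least 20 paths $v\,s^*s\,t$ in which $vs^*$ and $st$ are $R'$-edges of different colours. Any element other than $v,t$ lies in the $R'$-edges of at most two of these paths.

We have $e_{R'}(S_v,V(H)\setminus T_v)\le21N$. By (1) and the minimum degree of $H$, it follows that $|T_v|\ge(1/2-2\beta)N$. All vertices of $T_v$ are covered, since otherwise we could augment. Let $U_v$ be the set of their partners.

For distinct uncovered $v,v'$ we must have
$$e_H(U_v,U_{v'})<\beta N^2.\tag{2}$$
Otherwise (1) gives an $R'$-edge $t^*t'^*$ with $t\in T_v$ and $t'\in T_{v'}$. We can then greedily choose paths from $v$ to $t$ and from $v'$ to $t'$ to obtain an augmenting path whose five new edges have distinct colours.

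In case (ii), take $v,v'$ in opposite parts. Then $U_v,U_{v'}$ lie in opposite parts. As $H$ is complete bipartite apart from $o(N^2)$ edges, (2) fails.

In case (i), there are three uncovered vertices. Two of their sets, say $U$ and $U'$, have an intersection $I$ of size at least $N/10$. By (2), some vertex of $I$ has at most $20\beta N$ neighbours in $U\cup U'$. Hence $|U\cup U'|\le(1/2+21\beta)N$, and so $|I|\ge(1/2-25\beta)N$. But $I$ spans fewer than $\beta N^2$ edges, contradicting $\gamma$-density. ∎

**Lemma 4.** *Let $H$ be near-Latin and $k$-admissible, with $k=N/2-o(N)$ and at least $k+N^{0.94}$ colours. Then $H$ has a rainbow matching of size $k$.*

*Proof.* Delete $o(N)$ vertices so that $N=2k+1$ in case (i), or both parts have size $k$ in case (ii). Divide the elements into *groups*: the colour set $Z$, and either the vertex set in case (i) or the two parts in case (ii). Let $\Pi$ subtract from a function on the elements its mean on each group. Let $A$ be the adjacency matrix, extended by zero on colours.

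We claim that $T=I+\frac2N\Pi A$, acting on the image of $\Pi$, has an inverse of bounded $\ell_\infty$ operator norm. In case (ii) this holds because $\|T-I\|_\infty=o(1)$.

In case (i), the least eigenvalue of $A$ is at least $-(1/2-\Omega(1))N$. To see this, note that the largest is $N/2+o(N)$ and that $\operatorname{tr}A^2=N^2/2+o(N^2)$. An eigenvalue $-N/2+o(N)$ would force all remaining eigenvalues to have squares summing to $o(N^2)$, and hence $\operatorname{tr}A^3=o(N^3)$. This is impossible, as every neighbourhood spans $\Omega(N^2)$ edges. Thus $\|\phi\|_2=O(\|T\phi\|_2)$. The claim follows because $\|\phi-T\phi\|_\infty\le4\|\phi\|_2/\sqrt N$.

For $\phi$ in the image of $\Pi$, give each edge $e$ the weight $1+\sum_{z\in e}\phi(z)$. Let $\lambda$ be the resulting vector of loads. Each vertex misses $o(N)$ colours, each colour misses $o(N)$ vertices, and $\phi$ sums to zero on every group. Therefore
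$$\tfrac2N\Pi\lambda=b+(T+E)\phi,$$
where the vector $b$ and the operator $E$ have $\ell_\infty$ norm $o(1)$. So there is $\phi$ with $\|\phi\|_\infty=o(1)$ and $\Pi\lambda=0$.

The loads are now constant on each group. After scaling, all weights are $O(1/N)$, all vertex loads are 1, and all colour loads equal $N/(2|Z|)\le1-N^{-0.07}$. Apply Lemma 3. ∎

## 4. Near-Latin graphs

**Theorem 5.** *Let $\sigma\in\{0,1\}$. Let $H$ be near-Latin and $k$-admissible, with $k=N/2-o(N)$. If $H$ has at least $2k+3-2\sigma$ vertices and at least $k+\sigma$ colours, then it has a rainbow matching of size $k$.*

Throughout this section $H$ is near-Latin, with vertex set $V$ and colour set $Z$. Put $j=\lceil N^{0.94}\rceil$ and $m=\lceil N^{0.99}\rceil$.

**Proposition 6.** *There is a set $W$ of $t=o(N)$ colours and $2t+2j$ vertices with the following property. Let $L$ be a set of elements outside $W$ consisting of either*

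* *(A) three vertices and $j$ colours, or*
* *(B) one vertex and $j+1$ colours.*

*Then $W\cup L$ contains $t+j$ disjoint edges. If $H$ is bipartite, then $W$ has $t+j$ vertices in each part.*

Theorem 5 follows at once. Lemma 4 gives a rainbow matching of size $k-t-j$ in $H-W$. It leaves at least $3-2\sigma$ vertices and $j+\sigma$ colours of $H-W$ unused, and Proposition 6 supplies the remaining $t+j$ edges. We now prove Proposition 6.

### 4.1 Gadgets

A *pair* is an ordered pair of distinct vertices, also viewed as a set. A *selector* for disjoint pairs $f_1,\dots,f_d$ is a set $S$ of elements, disjoint from them, such that every $S\cup f_i$ is tiled. Absorbers of this kind appear in [9, 10].

Selectors can be composed. Suppose $S$ is a selector for $f_1,\dots,f_d,g$ and $S'$ is a selector for $g,f'_1,\dots,f'_{d'}$, and all these sets are disjoint. Then $S\cup g\cup S'$ is a selector for all the $f_i$ and $f'_i$.

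For $v\in V$ and $c\in Z$, write $vc$ for the neighbour of $v$ along colour $c$, if there is one. Let $\mathcal T=V^2\times Z^5$. Given $(x_1,x_2,a,b,c,d,e)\in\mathcal T$, put
$$y_1=x_1c,\quad y_2=x_2c,\quad r=x_1d,\quad x_3=re,\quad s=y_1e,\quad y_3=sd,$$
and define the *terminals* $F_i=(x_ia,\,y_ib)$ for $i=1,2,3$. The tuple is a *gadget* if all 14 vertices exist and are distinct, and the five colours are distinct. Its *interior* consists of the five colours and the eight vertices outside the terminals.

The interior is a selector for $F_1,F_2,F_3$. To tile it together with $F_i$, join $x_i,y_i$ to $F_i$ in colours $a,b$, and add the edges
$$\begin{array}{ll}
x_2y_2,\ rx_3,\ sy_3&\text{if }i=1,\\
x_1y_1,\ rx_3,\ sy_3&\text{if }i=2,\\
x_2y_2,\ x_1r,\ y_1s&\text{if }i=3.
\end{array}$$

**Lemma 7.** *All but $o(N^7)$ tuples in $\mathcal T$ are gadgets. Every pair $f$ is a terminal of at most $3N^5$ gadgets, and any given element outside $f$ lies in $O(N^4)$ of these.*

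*Proof.* The pattern consists of two trees. One is the path $x_2a,x_2,y_2,y_2b$, with labels $a,c,b$. The other consists of the path $x_1a,x_1,r,x_3,x_3a$ with labels $a,d,e,a$, the path $y_1b,y_1,s,y_3,y_3b$ with labels $b,e,d,b$, and the edge $x_1y_1$ with label $c$.

On every nontrivial path in either tree, some label occurs exactly once. Its colour is determined by the two end vertices and the other colours on the path.

For fixed colours, all vertices exist for all but $o(N)$ choices of each of $x_1,x_2$. Any specified coincidence of two vertices or two colours occurs for $O(N^6)$ tuples; for two vertices of one tree this follows from the previous paragraph. This proves the first assertion.

Now fix $F_i=(u,v)$. The path from $u$ to $v$ uses each of $a$ and $c$ exactly once. So the gadget is determined by five choices: $a,b,d,e$, and the vertex in any one position of the other tree.

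Fixing one further position of the gadget removes one choice. This is clear for $a,b,d,e$ and for vertices of the other tree. If $c$ is fixed, then $a$ is determined by $b,d,e$. A vertex of the same tree is joined to $u$ or $v$ by a path avoiding $c$, so fixing it determines one of $a,b,d,e$ from the other three. ∎

### 4.2 Classes of interchangeable pairs

Regard each gadget as a hyperedge joining its three terminals. Repeat the following operation for as long as possible. If a component $K$ has a nonempty subset $S$ with $|S|\le|K|/2$ such that fewer than $|S|N^5/\log^2N$ gadgets join $S$ to $K\setminus S$, delete those gadgets.

A pair belongs to such a set $S$ at most $2\log_2N$ times, since its component at least halves each time. So only $o(N^7)$ gadgets are deleted.

Call the final components that contain a gadget *classes*. In a class $K$, every set $S$ with $|S|\le|K|/2$ is joined to $K\setminus S$ by at least $|S|N^5/\log^2N$ surviving gadgets.

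Let $\Sigma_K$ be the set of surviving gadgets in $K$. Let $\mathcal T_K\supseteq\Sigma_K$ be the set of all tuples for which $F_1$ exists and lies in $K$. Call $K$ *flat* if $|\Sigma_K|\ge(1-\varepsilon)|\mathcal T_K|$. The sets $\mathcal T_K$ are disjoint, so we may choose $\varepsilon=o(1)$ such that flat classes contain $(1-o(1))|\mathcal T|$ surviving gadgets.

For flat $K$, let $\mu_K$ be the law of $F_2$ for a uniformly random member of $\Sigma_K$. Membership of $\mathcal T_K$ does not depend on $x_2$, while each coordinate of $F_2$ is an injective function of $x_2$ when the other parameters are fixed. Therefore
$$\text{under }\mu_K,\text{ each coordinate takes each value with probability at most }\frac{1+o(1)}N.\tag{3}$$

**Lemma 8.** *Let $K$ be flat, let $f_1,\dots,f_d\in K$ be disjoint with $2\le d\le100$, and let $U$ be a set of $O(N^{0.995})$ elements. Then $f_1,\dots,f_d$ have a selector of size $O(\log^6N)$ that is disjoint from $U$.*

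*Proof.* We may assume that $U$ contains all the $f_i$. First let $d=2$.

Define a random walk on $K$. From a pair $f$, each choice of a surviving gadget at $f$ and another terminal of it is taken with probability $1/(12N^5)$. With the remaining probability the walk stays at $f$. Its transition matrix $P$ satisfies (T4) with $\Phi=1/(12\log^2N)$. So, with $\ell=\lceil\log^6N\rceil$,
$$\frac1{2|K|}\le P^t(f,g)\le\frac3{2|K|}\qquad(t\ge\ell).\tag{4}$$

The *new elements* of a move are the interior of its gadget and the pair at which it arrives. By Lemma 7, from any position, the probability that the next step has a new element in a given set $U'$ is $O(|U'|/N)$. Consider one walk, or two independent walks, of total length $2\ell$. With probability $1-o(1)$, the sets of new elements of all moves are pairwise disjoint and avoid $U$.

Now take a walk of length $3\ell$ from $f_1$, conditioned to end at $f_2$. By (4), each of the following has density at most 3 with respect to the corresponding unconditioned walk or pair of independent walks:

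* its first $2\ell$ steps;
* its last $2\ell$ steps, reversed;
* its first $\ell$ steps together with its last $\ell$ steps, reversed.

Any two steps occur together in one of these. So with probability $1-o(1)$, all interiors and intermediate pairs are pairwise disjoint and avoid $U$. By composition, their union is a selector for $f_1,f_2$.

For $d>2$ we use induction. By (3), some pair in $K$ avoids $U$. It lies in at least $N^5/\log^2N$ surviving gadgets, so by Lemma 7 one of them avoids $U$. Let its terminals be $F_1,F_2,F_3$. Enlarging $U$ as we go, find disjoint selectors for $(f_1,\dots,f_{d-2},F_1)$, for $(F_2,f_{d-1})$ and for $(F_3,f_d)$. Compose these with the gadget. ∎

**Lemma 9.** *Let $Q$ be a family of at most $3m$ disjoint pairs in a flat class $K$. Let $0\le r\le|Q|$, and let $U\supseteq\bigcup Q$ have $O(N^{0.995})$ elements. There is a set $S$ of $O(m\log^6N)$ elements, disjoint from $U$, such that $S$ together with any $r$ pairs of $Q$ is tiled.*

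*Proof.* Take the graph in (T3) with $s=3m$, and identify $Q$ with a subset of $J'$. Choose $J_0\subseteq J'\setminus Q$ of size $s-r$, and delete the rest of $J'\setminus Q$. Using (3), identify the vertices of $J\cup J_0$ with disjoint pairs of $K$ that avoid $U$. Add edges if necessary so that every vertex of $I$ has degree at least 2.

By Lemma 8, choose for each vertex of $I$ a selector for its neighbours. We choose these disjoint from one another, from $U$, and from all the pairs. Let $S$ be the union of the selectors and the pairs in $J\cup J_0$.

If $Q'\subseteq Q$ has size $r$, a perfect matching from $I$ to $J\cup J_0\cup Q'$ assigns one pair to each selector. This gives the tiling. ∎

### 4.3 Hexagons

Pairs $f_i=(p_i,q_i)$, indexed by $i=1,2,3$ modulo 3, *close up* if every $q_ip_{i+1}$ is an edge. Whenever that edge exists, let $a_i$ be its colour.

Choose three tuples from $\mathcal T$ independently and uniformly. Their second terminals exist and close up with probability
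$$\frac{\operatorname{tr}A_H^{12}}{(N|Z|^3)^3}\ge\frac{\delta(H)^{12}}{N^3|Z|^9}=\frac18-o(1),$$
because these configurations correspond to closed walks of length 12. With probability $1-o(1)$, all three tuples are surviving gadgets of flat classes. By averaging, there are flat classes $K_1,K_2,K_3$, not necessarily distinct, such that independent $f_i\sim\mu_i:=\mu_{K_i}$ close up with probability at least $1/8-o(1)$. Fix these classes and put
$$(\nu_1,\nu_2,\nu_3,\nu_4)=(\mu_1,\mu_1,\mu_2,\mu_3).$$

For $s\in\{1,3\}$, take independent $(u,v)\sim\nu_s$ and $(u',v')\sim\nu_{s+1}$. Call a colour $c$ *bad* if, for one of these values of $s$,
$$\Pr\big(u'=vc\ \text{ and }\ \{u,v\}\cap\{u',v'\}\ne\varnothing\big)>N^{-3/2}.$$
Otherwise $c$ is *good*. These events are disjoint for different $c$, and the pairs intersect with probability $O(1/N)$. So there are $O(\sqrt N)$ bad colours.

A *hexagon* is a triple $(f_1,f_2,f_3)\in K_1\times K_2\times K_3$ of disjoint pairs that close up, such that $a_1,a_2,a_3$ are distinct good colours. Its elements are its six vertices and these three colours. They form a tiled set.

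A *request of type A* is a tuple $(w_1,w_2,w_3;c)$, and a *request of type B* is a tuple $(w_1;c,c')$. Here the $w_i$ are vertices and $c,c'$ are good colours. A *response* consists of a hexagon and four pairs $g_s=(u_s,v_s)$, all five disjoint, satisfying the following equations.

| | $u_1$ | $u_2$ | $u_3$ | $u_4$ |
|---|---|---|---|---|
| Type A | $w_1a_1$ | $v_1c$ | $w_2a_2$ | $w_3a_3$ |
| Type B | $w_1a_1$ | $v_1c$ | $v_2a_2$ | $v_3c'$ |

Each row specifies four edges, which cover the request. Of the elements $a_i,u_s,v_s$, they leave uncovered exactly $v_2,v_3,v_4$ in type A, and exactly $v_4,a_3$ in type B.

**Lemma 10.** *For every request, independent $f_i\sim\mu_i$ and $g_s\sim\nu_s$ form a response with probability $\Theta(N^{-4})$.*

*Proof.* The upper bound follows from (3), since each $u_s$ is prescribed by earlier choices.

For the lower bound, consider a different experiment. Choose the $f_i\sim\mu_i$ independently. For $s=1,\dots,4$, define $u_s$ by the table, and draw $g_s$ from $\nu_s$ conditioned on its first coordinate being $u_s$. Leave $g_s$ undefined if $u_s$ is undefined or has first-coordinate probability less than $1/(2N)$ under $\nu_s$. By (3), only $o(N)$ vertices have such small probability. It suffices to show that this experiment produces a response with probability at least $1/9$, since the required probability is then at least $(2N)^{-4}/9$.

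Call a possibly undefined random element *diffuse* if it takes each value with probability $O(1/N)$. A pair is diffuse if both its coordinates are. We use two observations.

First, $a_i$ is diffuse given the two pairs other than $f_i$, and also given the two pairs other than $f_{i+1}$. This follows from (3) and properness. In particular, the $f_i$ form a hexagon with probability at least $1/8-o(1)$.

Second, suppose that $u_s=wa$ and that, under some conditioning on earlier choices, one of $w,a$ is fixed and the other is diffuse. Then $u_s$ is diffuse. The probability that $w,a$ are defined but $g_s$ is not is $o(1)$. Moreover, $g_s$ takes each value $g$ with probability at most $O(1/N)\cdot2N\nu_s(g)=O(\nu_s(g))$, so $g_s$ is diffuse.

These observations give the following.

1. The pairs $g_1,g_2$ are diffuse given $f_1$, and also given $(f_2,f_3)$.
2. The pairs $g_3,g_4$ are diffuse given $(f_1,f_2,g_1,g_2)$, since $f_3$ is independent of these.
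3. The pairs $g_3,g_4$ are diffuse given $f_3$. In type A, this is because $a_2,a_3$ are diffuse. In type B, condition also on $f_2$; then $a_2$ is fixed and $v_2$ is diffuse.
4. In type A, $g_4$ is diffuse given $(f_2,f_3,g_3)$, since $f_1$ is independent of these.

They also show that, with probability at least $1/8-o(1)$, we have a hexagon and all $g_s$ are defined.

Statements 1–4 give probability $O(1/N)$ for every possible intersection except $g_1\cap g_2$ and, in type B, $g_3\cap g_4$. The law of $(g_1,g_2)$ is at most $O(N)$ times $\nu_1\times\nu_2$, and it is supported on $u_2=v_1c$. Since $c$ is good, $g_1$ and $g_2$ intersect with probability $O(N^{-1/2})$. The same argument applies to $g_3,g_4$ in type B. ∎

**Lemma 11.** *There are a family $\mathcal C$ of at most $m$ hexagons and families $Q_s$ of at most $m$ pairs in the support of $\nu_s$, for $s=1,\dots,4$, with the following properties. All members of these five families are pairwise disjoint. Every request has more than $5j$ pairwise disjoint responses in $\mathcal C\times Q_1\times\dots\times Q_4$.*

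*Proof.* Take $m$ independent samples from each of $\mu_1\times\mu_2\times\mu_3,\nu_1,\dots,\nu_4$. Discard the triples that are not hexagons. Of the remaining samples, retain those that are disjoint from all the others.

Fix a request. A sample contains any given element with probability $O(1/N)$. So, given that five specified samples form a response, all five are retained with probability $1-O(m/N)$. By Lemma 10, the expected number of retained responses is $\Omega(m^5N^{-4})=\Omega(N^{0.95})$.

As retained samples are disjoint, a retained response is determined by any one of its hexagon, $g_1$ and $g_2$. In type A it is also determined by $g_3$ or by $g_4$. In type B, $g_3$ and $g_4$ determine each other. Thus two distinct retained responses can overlap only in type B, and then they share exactly $g_3,g_4$.

Given the first response, the three other samples of the second must satisfy $u_2=v_1c$, which has probability $O(1/N)$. They must then have prescribed values of $a_1$ and $a_2$, which has probability $O(N^{-2})$. So the expected number of overlapping pairs of responses is $O(m^8N^{-7})=O(N^{0.92})$.

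Let $\xi$ be the maximum number of disjoint retained responses. We have shown that $\mathbb E\xi=\Omega(N^{0.95})$. Each sample has at most nine elements, so changing one sample changes the retention of at most 18 others. Hence it changes $\xi$ by at most 19. McDiarmid's inequality gives $\Pr(\xi\le5j)\le\exp(-\Omega(N^{0.91}))$. Take a union bound over the $O(N^4)$ requests. ∎

### 4.4 Proof of Proposition 6

Let $\mathcal C_i$ be the family of pairs $f_i$ of the hexagons in $\mathcal C$. Apply Lemma 9 three times to obtain sets $S_1,S_2,S_3$, disjoint from one another and from everything in Lemma 11, such that:

* $S_1$ together with any $|Q_1|+|Q_2|-j$ pairs of $\mathcal C_1\cup Q_1\cup Q_2$ is tiled;
* $S_2$ together with any $|Q_3|$ pairs of $\mathcal C_2\cup Q_3$ is tiled;
* $S_3$ together with any $|Q_4|$ pairs of $\mathcal C_3\cup Q_4$ is tiled.

Let $W$ be the union of the $S_i$ and all the hexagons and pairs. Greedily add further disjoint edges so that $W$ contains every bad colour.

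Removing $j$ pairs of $Q_1$ from $W$ leaves a tiled set. So $W$ has $t$ colours and $2t+2j$ vertices for some $t=o(N)$. The vertices of each pair in $Q_1$ are joined by a path of length 3. Hence $W$ is balanced if $H$ is bipartite.

Given $L$, we perform $j$ rounds, maintaining a pool of uncovered elements that is initially $L$. In each round, form a request from the vertices in the pool and one of its colours in case (A), or two distinct colours in case (B). All colours in the pool are good. By Lemma 11 there is a response none of whose five members has been used before. Take its four edges, and replace the request in the pool by $v_2,v_3,v_4$ in case (A), or by $v_4,a_3$ in case (B).

Each round preserves the number of vertices in the pool and reduces its number of colours by one. It also uses one pair from each $Q_s$ and releases the three pairs of one hexagon.

After $j$ rounds, the unused pairs and the released pairs therefore have exactly the numbers required by $S_1,S_2,S_3$. Tile them together with these sets. The unused hexagons and the added edges are tiled on their own. We obtain disjoint edges that use all colours of $W\cup L$ in case (A), and all but one in case (B). In both cases there are $t+j$ edges. ∎

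## 5. Proof of Theorem 1

Suppose the theorem is false. Then there are $\sigma\in\{0,1\}$ and a sequence of graphs $G$ with $k\to\infty$ such that
$$\delta(G)\ge k+\sigma,\qquad n\ge2k+3-2\sigma,$$
and $G$ has no rainbow matching of size $k$. By (T1), $n<4k$. Passing to a subsequence, we may assume that $n/k\to2+\alpha$ and that one of the following holds.

* **Case 1:** $\alpha=0$, and some set of $n/2-o(n)$ vertices spans $o(n^2)$ edges.
* **Case 2:** $\alpha>0$, or $G$ is $\gamma$-dense for a fixed $\gamma$.

### 5.1 Case 1

The minimum degree gives a partition $V(G)=X\cup Y$ into sides of size $n/2+o(n)$ with $n^2/4-o(n^2)$ cross edges. All but $o(n)$ vertices have $n/2-o(n)$ neighbours across the partition. Move each exceptional vertex to the side where it has fewer neighbours. Now every vertex lies in at least $n/5$ cross edges. Assume $|X|\ge|Y|$.

The next lemma uses exchanges in the spirit of [4].

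**Lemma 12.** *Let $Z$ be a set of colours with $i:=\max(0,k+\sigma-|Z|)=o(n)$. Call an edge red if its colour is not in $Z$. Let $D$ be a set of $o(n)$ vertices. There is a rainbow matching $P$ with $o(n)$ edges, at least $i$ of them red, that covers $D$ and leaves at least $k-|P|$ vertices uncovered on each side.*

*Proof.* Let $d(P)$ be the number of edges of $P$ inside $X$ minus the number inside $Y$. The last requirement says that
$$k-|Y|\le d(P)\le|X|-k.\tag{5}$$
We can cover $D$ greedily with cross edges at the end, so we ignore $D$. Note that every vertex lies in at least $i$ red edges.

*An exchange.* Suppose $P$ has $o(n)$ edges, of which $t<i$ are red. Let $T$ be the set of uncovered vertices on one side. An edge is *private* to an element $z$ of $P$ if it is red, meets $T$, and meets $\bigcup P$ exactly in $z$. Call $z$ *movable* if it lies in a red edge of $P$ and has at least 20 private edges.

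We claim that there is a red edge $f$ meeting $T$ such that every red edge of $P$ that meets $f$ has a movable element outside $f$.

If some edge of $P$ has two movable elements, let $f$ be private to one of them. Otherwise there are $g\le t$ movable elements. At least $(t+1-g)|T|/2$ red edges meet $T$ and avoid all of them. A non-movable element of a red edge of $P$ lies in at most $19+3|P|$ red edges meeting $T$. So the $t-g$ red edges of $P$ without a movable element meet only $(t-g)\cdot o(n)$ such edges. Hence some red edge meeting $T$ avoids both these $t-g$ edges and all movable elements. This proves the claim.

The edge $f$ meets at most two edges of $P$. Replace each red one by a private edge of a movable element outside $f$. The replacements can be chosen disjoint from $f$, from each other, and from any three prescribed elements outside $\bigcup P$. Then delete any non-red edge meeting $f$, and add $f$.

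This exchange increases the number of red edges by one and the size by at most one. Every new edge has an end in $T$. Every removed edge has a vertex in a new edge: a removed red edge has two elements in new edges, and a non-red edge can meet $f$ only in a vertex.

*The lower bound in (5).* By (T1), $G[X]$ has a rainbow matching $P$ of size $\max(0,k-|Y|)$. Apply exchanges with $T\subseteq X$ until there are at least $i$ red edges. No edge inside $Y$ is created, and each removed edge inside $X$ gives rise to its own new edge inside $X$. So $d(P)\ge k-|Y|$.

*The upper bound in (5).* If $d(P)>|X|-k$, perform the following operations, stopping as soon as $d(P)\le|X|-k$. First delete the non-red edges one at a time; they all lie inside $X$. Then repeatedly choose an edge $e_0\in P$ inside $X$, which exists since $d(P)>0$.

If $P-e_0$ has at least $i$ edges, delete $e_0$. Otherwise find an exchange for $P-e_0$ with $T\subseteq Y$, choosing the replacements disjoint from $e_0$. Make the replacements one at a time, and then replace $e_0$ by $f$.

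Each repetition reduces the number of edges inside $X$, so the process stops. Each single operation keeps at least $i$ red edges and changes $d(P)$ by at most 2. At the end, therefore, $d(P)\ge|X|-k-1\ge k-|Y|$. ∎

For a cross edge $e$, let $m(e)\le n/2$ be the number of cross edges with the same colour as $e$. Passing to a subsequence, there are two possibilities. In both we write $k'=k-|P|$.

**The average of $m(e)$ is $n/2-o(n)$.** Then there is a set $Z$ of $n/2+o(n)$ colours, each on $n/2-o(n)$ cross edges. Outside a set $D$ of size $o(n)$, every vertex lies in $n/2-o(n)$ of these edges. Take $P$ from Lemma 12.

Let $H$ consist of the cross edges that have colours in $Z$ and are disjoint from $P$. It is near-Latin and $k'$-admissible. It has at least $2k'+3-2\sigma$ vertices and at least $|Z|-(|P|-i)\ge k'+\sigma$ colours. Theorem 5 extends $P$ to size $k$, a contradiction.

**The average of $m(e)$ is $n/2-\Omega(n)$.** Apply Lemma 12 with $Z$ the set of all colours and $D$ the set of exceptional vertices. Choose $k'$ uncovered vertices on each side. Let $H$ consist of the cross edges between them that are disjoint from $P$, so that $\delta(H)=k'-o(n)$.

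Complete $H$ to $K_{k',k'}$ using distinct new colours. If colour $c$ now has $(1-s_c)k'$ edges, give each of them the value $s_c\in[0,1]$. Let $r(v)$ be the average value of the edges at $v$, and let $\bar s=\Omega(1)$ be the overall average. Give an edge $uv$ of colour $c$ the weight
$$\frac1{k'}\Big(1+\frac{s_c-r(u)-r(v)+\bar s}3\Big).$$
These weights are positive and $O(1/n)$, and every vertex has load 1. The sum of $r(v)$ over the vertices covered by colour $c$ is at least $2k'(\bar s-s_c)$. So the load of $c$ is at most
$$1-s_c+\frac{s_c+\bar s}3-\frac{2(\bar s-s_c)}3=1-\frac{\bar s}3.$$
Restricting to $H$ loses weight $o(n)$. Lemma 3, with constant $p$, extends $P$ to size $k$. This contradiction completes Case 1.

### 5.2 Case 2

**Step 1: duality.** Let $p=1/\log n$. Let $\nu$ be the maximum total weight of a fractional matching with edge weights at most $n^{-1/2}$ and colour loads at most $1-p$. Lemma 2 gives $\nu\le k+o(n)$. If $\alpha=0$, then Lemma 3 gives $\nu\le k-\eta pn$.

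By linear programming duality, there are $y(v),z(c),s(e)\in[0,1]$ such that
$$y(u)+y(v)+z(c)+s(e)\ge1\quad\text{for every edge }e=\{u,v,c\},$$
$$\sum y+(1-p)\sum z+n^{-1/2}\sum s=\nu.$$
At most $n^{3/4}$ vertices satisfy $\sum_{e\ni v}s(e)>n^{3/4}$. Raise $y$ to 1 at these vertices and set $s=0$ on their edges.

Let $y$ attain its minimum $y_0$ at $v_0$, and put $\tau=1-2y_0$. Give the elements the weights $w(v)=y(v)-y_0$ and $w(c)=z(c)$. Extend $w$ additively to sets, and let $w_{\rm tot}$ be the total weight. Every edge satisfies $w(e)\ge\tau-s(e)$. Summing over $k$ edges at $v_0$ gives $w_{\rm tot}\ge\tau k-n^{3/4}$. Hence
$$k+(n-2k)y_0-n^{3/4}\ \le\ ny_0+w_{\rm tot}\ \le\ \nu+n^{3/4}+p\sum z\ \le\ k+o(n).$$

It follows that $w_{\rm tot}=\tau k+o(n)$. If $\alpha>0$, it also follows that $y_0=o(1)$. If $\alpha=0$, the bound $\nu\le k-\eta pn$ gives $\sum z=\Omega(n)$. In both cases $\tau=\Omega(1)$.

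Divide $w$ and $s$ by $\tau$. The element weights remain bounded, and now
$$w_{\rm tot}=k+o(n),\qquad w(e)\ge1-s(e),\qquad\sum_{e\ni v}s(e)=o(n)\ \text{ for every }v.$$
For any vertex $v$ with $w(v)=o(1)$, summing over all edges at $v$ shows that:

* **(P1)** $v$ has degree $k+o(n)$;
* **(P2)** the elements lying in no edge at $v$ have total weight $o(n)$;
* **(P3)** $\sum_{e\ni v}|w(e)-1|=o(n)$.

**Step 2: structure.** Let $A$ be the set of vertices of weight greater than $\theta$. Let $B$ be the set of colours at $v_0$ of weight greater than $\theta$. We can choose $\theta=o(1)$ so that

* **(P4)** every subset of $A\cup B$ of weight $o(n)$ has size $o(n)$.

To do so, pass to a subsequence on which, for each fixed integer $r$, the threshold $1/r$ gives $|A\cup B|=(\lambda_r+o(1))n$. Then let $\theta\to0$ so slowly that $|A\cup B|=(\sup_r\lambda_r+o(1))n$.

Put $L=V(G)\setminus A$. By (P2) at $v_0$, the elements outside $A\cup B$ have total weight $o(n)$. In particular, $|B|=\Omega(n)$ if $\alpha=0$.

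Let $v\in L$. By (P2) and (P4), all but $o(n)$ elements of $A\cup B$ lie in edges at $v$. Thus $|A|,|B|\le k+o(n)$. By (P3), all but $o(n)$ edges at $v$ meet $A\cup B$.

We have $|L|\ge k+\Omega(n)$. This is clear if $\alpha>0$. If $\alpha=0$ and $|L|=k+o(n)$ along a subsequence, then each vertex of $L$ has $k-o(n)$ neighbours in $A$. By (P1), $L$ spans $o(n^2)$ edges, contradicting $\gamma$-density.

Next we show that only $o(n^2)$ edges meet all of $L,A,B$. All but $o(n)$ vertices $u\in A$ have $|L|-o(n)$ edges to $L$, and, by (P3), satisfy $\sum|w(e)-1|=o(n)$ over these edges. Fix such a vertex $u$. As $|L|-|B|=\Omega(n)$, there are $\Omega(n)$ of these edges with colours outside $B$. Their elements other than $u$ have total weight $o(n)$, so $w(u)=1+o(1)$. Consequently, the colours on all edges from $u$ to $L$ have total weight $o(n)$. By (P4), only $o(n)$ of them belong to $B$, as required.

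Let $H$ consist of the edges inside $L$ with colours in $B$, together with the edges between $L$ and $A$ with colours outside $B$. We have shown that $H$ contains all but $o(n^2)$ of the edges meeting $L$. Also, all but $o(n^2)$ members of $L\times(A\cup B)$ lie in an edge of $H$. With (P1), this gives $|A|+|B|=k+o(n)$.

**Step 3: cleaning.** Pass to a subsequence on which $|A|/n$ and $|B|/n$ converge. Remove $o(n)$ elements from $L,A,B$, and from $H$, so that:

* each of $A,B$ is empty or has size $\Omega(n)$;
* every vertex of $L$ shares an edge of $H$ with all but $o(n)$ elements of $A\cup B$, and conversely;
* $i:=k+\sigma-|A|-|B|$ is nonnegative.

Let $D$ be the set of removed vertices. The graph $G-(A\cup B)$ has minimum degree at least $i$, and $i=o(n)$. By (T1) it has a rainbow matching $P$ of size $i$.

If $\alpha=0$, extend $P$ to cover $D$ as follows. At an uncovered vertex of $D$, at most $\min(|A|,|B|)\le(k+1)/2$ edges contain two elements of $A\cup B$, and only $o(n)$ edges meet $P$. So we can add an edge containing at most one element of $A\cup B$. Remove that element from $A\cup B$. If there is no such element, remove an arbitrary colour from $B$ instead.

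Delete the removed elements and all elements of $P$ from $H$ and $L$. Put $k'=k-|P|$. The first two properties above still hold, and $|A|+|B|=k'+\sigma$. Moreover,
$$|L|+|A|\ge\begin{cases}2k'+3-2\sigma&\text{if }\alpha=0,\\ 2k'+\Omega(n)&\text{if }\alpha>0.\end{cases}$$
It remains to find a rainbow matching of size $k'$ in $H$.

**Step 4: completion.** Suppose first that $\alpha=0$ and $A=\varnothing$. Then $H$ is near-Latin. It differs from $G$ by $o(n)$ vertices and $o(n^2)$ edges, so it is $\gamma/2$-dense. Theorem 5 gives the required matching.

Otherwise, if $\sigma=1$, discard one element of $A\cup B$, taking it from $B$ if possible. Now $|A|+|B|=k'$. Put $q_1=2|B|/|L|$ and $q_2=|A|/|L|$. Then $q_1+q_2\le1$, and each of $q_1,q_2$ is at most $1-\Omega(1)$. When $\alpha=0$, the latter holds because both $A$ and $B$ have linear size.

Independently place each vertex of $L$ in $L_1$, in $L_2$, or in neither, with probabilities $q_1$, $q_2$ and $1-q_1-q_2$. With high probability, the following hold in $H$:

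* $|L_1|=2|B|+o(n)$ and $|L_2|=|A|+o(n)$;
* every element of $L_1\cup B$ lies in $q_1|B|+o(n)$ edges inside $L_1$;
* every colour of $B$ has $\Omega(n)$ edges inside $L\setminus L_1$;
* every colour has at most $q_2|A|+o(n)$ edges between $A$ and $L_2$.

If $B\ne\varnothing$, apply Lemma 2 with uniform weights inside $L_1$. This gives a rainbow matching using all but $o(n)$ colours of $B$. Extend it greedily inside $L\setminus L_1$ to use all of $B$.

At least $|A|$ vertices of $L$ remain uncovered, including all but $o(n)$ vertices of $L_2$. If $A\ne\varnothing$, choose a set $L_3$ of exactly $|A|$ uncovered vertices of $L$ with $|L_3\setminus L_2|=o(n)$. The bipartite graph $H[A,L_3]$ has minimum degree $|A|-o(n)$. The constant weight $1/|A|$ is a fractional matching of total weight $|A|-o(n)$ with colour loads at most $q_2+o(1)$. By Lemma 3, this graph has a perfect rainbow matching, and its colours lie outside $B$.

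Together these matchings have $|A|+|B|=k'$ edges. Adding $P$ gives a rainbow matching of size $k$ in $G$. This contradiction proves Theorem 1. ∎

**Remark.** For large $k$, Theorem 1 leaves four possible values of $f(k)$, and the largest occurs infinitely often. We do not determine the value for every $k$. For odd $k$, the equality $f(k)=2k$ would imply Ryser's conjecture for Latin squares of order $k$.
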